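\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Cone}{\mathscr{C}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Delocalization of sub-Riemannian eigenfunctions]{Delocalization of sub-Riemannian eigenfunctions for Anosov Reeb flows in dimension $3$}
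\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider perturbed sub-Riemannian Laplacians on a closed contact $3$-manifold with Anosov Reeb dynamics, such as the unit tangent bundle of a negatively curved surface. We prove that the part of a quantum limit carried by each Landau level charges every open set uniformly, and that its entropy is at least half of its Lyapunov exponent. The same holds for the mass at subcritical frequencies exceeding the elliptic one by an arbitrarily small power of its logarithm. Over a hyperbolic surface, it holds for all the mass that escapes at infinity. As a consequence, all but $O(\lambda^{3/2}(\log\lambda)^\delta)$ of the $\asymp\lambda^2$ eigenfunctions below $\lambda$ are uniformly bounded from below on any given open set, and the exponent $3/2$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a smooth, closed and connected $3$-manifold, endowed with a smooth positive density $d\mu$ and with an oriented contact distribution $D$ carrying a metric. Let $\alpha$ be the contact form such that $d\alpha|_D$ is the area form of $D$, and let $X$ be its Reeb vector field. In terms of a local orthonormal frame $(X_2,X_3)$ of $D$, the sub-Riemannian Laplacian is
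$$-\Delta_{\rm sR}:=X_2^*X_2+X_3^*X_3.$$
We write $H_1,H_2,H_3$ for the Hamiltonians of $X,X_2,X_3$. The characteristic cone $\Sigma:=\{H_2=H_3=0\}\setminus 0$ has two components $\Sigma^\pm:=\Sigma\cap\{\pm H_1>0\}$. The main example is the unit tangent bundle $\M=SM$ of a compact oriented surface. There, $X$ is the geodesic vector field and $\Delta_{\rm sR}=X_\perp^2+V^2$, where $V$ is the vertical field and $X_\perp=[X,V]$.

Given $Q,W\in\mathcal{C}^\infty(\M,\IR)$ with $\|Q\|_{\mathcal C^0}<1$, we study, as Arnaiz and Rivi\`ere did on $SM$ in~\cite{AR}, the hypoelliptic operator
$$\widehat P_h:=-h^2\Delta_{\rm sR}+\frac{h^2}{2i}\big(QX-(QX)^*\big)+W$$
and sequences of eigenfunctions
\begin{equation}\label{e:eigen}
\widehat P_h\psi_h=\lambda_h\psi_h,\qquad\|\psi_h\|_{L^2}=1,\qquad\lambda_h\to\lambda_0>\max W\quad\text{as } h\to0^+.
\end{equation}
These functions may oscillate at any frequency between $h^{-1}$ and $h^{-2}$. Our aim is to show that hyperbolicity of the Reeb dynamics forces their subelliptic part to be delocalized.

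\subsection{Quantum limits and their subelliptic components}

Fix a Riemannian Laplacian $\Delta'$ on $\M$ and set $\Lambda:=(1-\Delta')^{1/2}$. Fix also a smooth nondecreasing function $\Theta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We identify $|u|^2$ with the measure $|u|^2d\mu$ and we extract subsequences freely. The quantum limit of $(\psi_h)$ is $\nu:=\lim|\psi_h|^2$. We set
$$\nu_\infty:=\lim_{b\to\infty}\lim_{h\to0}\Big|\Theta\Big(\frac{h\Lambda}{b}\Big)\psi_h\Big|^2,\qquad
\nu^\sharp:=\lim_{\delta\to0^+}\lim_{h\to0}\Big|\Theta\Big(\frac{h\Lambda}{|\log h|^\delta}\Big)\psi_h\Big|^2.$$
Thus $\nu^\sharp\le\nu_\infty\le\nu$. The measure $\nu_\infty$ is the mass escaping at infinity. The measure $\nu^\sharp$ differs from it only by the mass at frequencies $h^{-1}\ll|\xi|\le h^{-1}|\log h|^{o(1)}$.

For $k\ge0$, restrict the semiclassical measure of $(\psi_h)$ with Planck constant $h^2$ to the \emph{Landau level}
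\begin{equation}\label{e:level}
\Big\{z\in\Sigma:\ H_1(z)=\frac{\lambda_0-W}{Q\pm(2k+1)}\Big\},
\end{equation}
and denote by $\nu^\pm_{k,\infty}$ the projection of this restriction on $\M$. We then define $\overline\nu_\infty$ and $\overline\nu^\sharp$ by
$$\nu_\infty=\overline\nu_\infty+\sum_{k\ge0}\big(\nu^+_{k,\infty}+\nu^-_{k,\infty}\big),\qquad
\nu^\sharp=\overline\nu^\sharp+\sum_{k\ge0}\big(\nu^+_{k,\infty}+\nu^-_{k,\infty}\big).$$
The first decomposition is the one of~\cite{AR}. The main result of that article says that $(\lambda_0-W)\nu^\pm_{k,\infty}$ and $(\lambda_0-W)\overline\nu_\infty$ are invariant under the Reeb flows of
$$\alpha_k^\pm:=\frac{\lambda_0-W}{1\pm Q/(2k+1)}\,\alpha\qquad\text{and}\qquad\overline\alpha:=(\lambda_0-W)\,\alpha$$
respectively. Its authors ask what more can be said when $M$ is negatively curved. Invariance alone allows, for instance, a measure carried by one closed geodesic.

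\subsection{Delocalization under an Anosov assumption}

For an Anosov flow in dimension $3$, we denote by $\chi(q)$ the positive Lyapunov exponent of the point $q$. The last part of our main theorem involves the following condition.
\begin{itemize}
\item[(I)] $W\equiv0$ and, on a conic neighborhood of $\Sigma$, there is a smooth function, homogeneous of degree $1$ and equal to $|H_1|$ on $\Sigma$, which Poisson commutes with $H_2^2+H_3^2$.
\end{itemize}
It holds on $SM$ when $M$ is hyperbolic and $W\equiv0$, see Section~\ref{s:hyp}.

\begin{theo}\label{t:main}
Let $(\psi_h)$ satisfy~\eqref{e:eigen} and let $(m,\beta)$ be one of the pairs
$$\big((\lambda_0-W)\nu^\pm_{k,\infty},\,\alpha_k^\pm\big),\quad k\ge0,\qquad\text{or}\qquad\big((\lambda_0-W)\overline\nu^\sharp,\,\overline\alpha\big).$$
Suppose that the Reeb flow of $\beta$ is Anosov. Then $m$ is invariant under this flow, and the following hold.
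\begin{enumerate}
\item For every nonempty open set $\cO\subset\M$, there is $c_\cO>0$, independent of the sequence $(\psi_h)$, such that $m(\cO)\ge c_\cO\,m(\M)$.
\item If $m\neq0$, the probability measure $m_1:=m/m(\M)$ satisfies
$$h_{\rm KS}(m_1)\ge\frac12\int_\M\chi\,dm_1.$$
\end{enumerate}
If $Q\equiv0$, the same is true for the pair $((\lambda_0-W)\nu^\sharp,\overline\alpha)$. Under~{\rm(I)}, one can replace $\overline\nu^\sharp$ and $\nu^\sharp$ by $\overline\nu_\infty$ and $\nu_\infty$.
\end{theo}

All these flows are Anosov when $X$ is Anosov and $Q$, $W$ are small in $\mathcal C^2$. A more precise statement, on the ergodic components of $m$, is given in Theorem~\ref{t:precise}. In the unperturbed case we deduce a lower bound for individual eigenfunctions.

\begin{coro}\label{c:control}
Suppose that $X$ is Anosov and let $\cO\subset\M$ be open and nonempty. There is $c>0$ such that, for every $\delta>0$, every large enough $\lambda$ and every normalized solution of $-\Delta_{\rm sR}\psi=\lambda\psi$,
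$$\big\|\one_{\{\Lambda\le\sqrt\lambda(\log\lambda)^\delta\}}\psi\big\|_{L^2}\le\tfrac12\quad\Longrightarrow\quad\|\psi\|_{L^2(\cO)}\ge c.$$
In any orthonormal eigenbasis, the number of elements with eigenvalue at most $\lambda$ and $\|\psi\|_{L^2(\cO)}<c$ is $O_\delta(\lambda^{3/2}(\log\lambda)^\delta)$. Under~{\rm(I)}, it is $O(\lambda^{3/2})$.
\end{coro}

The total number of eigenvalues below $\lambda$ is $\asymp\lambda^2$~\cite{CHT}.

\begin{rema}
Some restriction on the frequencies is necessary. Over any hyperbolic surface, Proposition~\ref{p:sharp} produces $\gtrsim\lambda^{3/2}$ orthonormal eigenfunctions whose mass on a fixed open set tends to $0$. Without~(I), we prove nothing about the remaining measure $\nu_\infty-\nu^\sharp$.
\end{rema}

\subsection{Related results}

For the Riemannian Laplacian with Anosov geodesic flow, positivity of the entropy of semiclassical measures is due to Anantharaman~\cite{An}. The lower bound by half of the Lyapunov exponent is due to Anantharaman and Nonnenmacher~\cite{AN} in constant curvature and to Rivi\`ere~\cite{Ri10} on surfaces. Uniform lower bounds on open sets were obtained by Dyatlov and Jin~\cite{DJ} on hyperbolic surfaces and by Dyatlov, Jin and Nonnenmacher~\cite{DJN} on Anosov surfaces. Both works use the fractal uncertainty principle of Bourgain and Dyatlov~\cite{BD}, as we do. See~\cite{No} for a recent survey. The form of Theorem~\ref{t:precise} is modeled on the results of Faure and Nonnenmacher~\cite{FN} and of Brooks~\cite{Br} for quantum cat maps.

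For contact sub-Laplacians in dimension $3$, Colin de Verdi\`ere, Hillairet and Tr\'elat~\cite{CHT} proved the Reeb invariance of $\nu_\infty$ when $Q=W=0$. They also proved quantum ergodicity when the Reeb flow is ergodic, which concerns an unspecified subsequence of density one. Additional invariance properties for periodic Reeb flows were found in~\cite{Ri23}. To our knowledge, no entropy bound and no support theorem were known in the subelliptic regime.

The Riemannian theorems do not apply here, for two reasons. First, the effective operator on a Landau level quantizes a general Reeb flow, and it depends on the index of the level, which is unbounded. Second, at frequencies close to $h^{-1}$, the normal form does not decouple the levels with the required accuracy. One then has to work with the full geodesic flow, which is only partially hyperbolic and contains a rotation of unbounded speed.

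\subsection{A few words on the proof}

At frequency $\hbar^{-1}$, we commute the operator with one test function. It is the integral of an observable along the flow, stopped when the expansion reaches $\hbar^{-1/2}$. Stopping at this local Ehrenfest time is an idea of~\cite{Ri10,DJN}. At the scale $\hbar^{1/2}$, the commutator depends only on the unstable coordinate. The analogous object for the reversed flow depends only on the stable one. The two cannot be large simultaneously, by an uncertainty principle on the line. This argument requires no regularity of the invariant bundles beyond continuity, and it tolerates slowly expanding center directions. This is why it covers both regimes described above.

\subsection{Organization of the article}

Section~\ref{s:conv} fixes the conventions and Section~\ref{s:nf} gives a global normal form near $\Sigma$. The test functions are constructed in Section~\ref{s:test}. In Section~\ref{s:unc}, they yield an uncertainty inequality for a class of measures that we call admissible. Section~\ref{s:red} shows that the measures of Theorem~\ref{t:main} belong to this class, and Section~\ref{s:summary} concludes the proofs. Hyperbolic surfaces are discussed in Section~\ref{s:hyp}. Two lemmas of semiclassical analysis are proved in Appendix~\ref{a:pdo}.

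\section{Semiclassical conventions}\label{s:conv}

\subsection{Reduction to a homogeneous operator}

We identify functions with half-densities by means of $d\mu$. The unstable bundle of an Anosov Reeb flow is a line subbundle of $D$. Hence $D$ is trivial on $\M$ or on a connected double cover. Our statements descend from such a cover, so we assume that $D$ is trivial.

Set
$$f:=(\lambda_h-W)^{-1/2},\qquad L:=h^{-2}f(\widehat P_h-W)f,\qquad\phi:=f^{-1}\psi_h,\qquad\lambda:=h^{-2}.$$
Then $L\phi=\lambda\phi$ and $|\phi|^2\to(\lambda_0-W)\nu$. The differential operator $L$ has principal symbol $p:=f^2(H_2^2+H_3^2)$ and subprincipal symbol $f^2QH_1$. It depends on $h$ only through $\lambda_h$. All the constructions of Section~\ref{s:nf} depend smoothly on this parameter, which we omit from the notation.

Put $\rho:=f^2|H_1|$. The cone $\Sigma$ is symplectic and $|\{fH_2,fH_3\}|=\rho$ on it. If $F>0$ is a function on $\M$, the Hamiltonian field of $F|H_1|$ on $\Sigma^\pm$ projects to $\pm$ the Reeb field of $\alpha/F$. We write $\mathsf H_a$ for the Hamiltonian field of $a$.

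\subsection{Symbols at the scale $\hbar^{1/2}$}

The letter $\hbar$ denotes an auxiliary Planck constant. Fix a compact set $K\subset T^*\M\setminus0$. The class $S_{1/2}$ consists of families of smooth functions supported in $K$ with $|\nabla^lc|\le C_l\hbar^{-l/2}$ for all $l$. We quantize them by a fixed partition of unity on $\M$ and the Weyl quantization in charts. By the Calder\'on--Vaillancourt theorem, $\Op(c)$ is bounded on $L^2$.

\begin{lemm}\label{l:calculus}
Let $A$ be a semiclassical pseudodifferential operator whose Weyl symbol near $K$ is $a+\hbar a_1$ in each chart, with $a$ and $a_1$ bounded in $\mathcal C^\infty$. For $c\in S_{1/2}$, one has in operator norm
$$\frac i\hbar[A,\Op(c)]=\Op(\mathsf H_ac)+O(\hbar^{1/2}),\qquad\frac12\big(A\Op(c)+\Op(c)A\big)=\Op(ac)+O(\hbar).$$
\end{lemm}

A \emph{blow-up} of a sequence $(c_n)$ is a limit in $\mathcal C^\infty_{\rm loc}$, along a subsequence, of functions $v\mapsto c_n(z_n+\hbar_n^{1/2}v)$ written in a chart. The next lemma is a phase space version of the description of essential spectra by limit operators, see for instance~\cite{LS}. We write $\Op_1^w$ for the Weyl quantization with Planck constant $1$.

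\begin{lemm}\label{l:blowup}
Let $c_n\in S_{1/2}$ be real, with $\hbar_n\to0$. If $\Op_1^w(c)\le0$ for every blow-up $c$, then $\limsup\la\Op(c_n)u_n,u_n\ra\le0$ for every bounded sequence $(u_n)$ in $L^2$.
\end{lemm}

\subsection{Localization of the eigenfunctions}

For $0<\hbar\le h$, set $\tau:=\hbar^2\lambda$.

\begin{lemm}\label{l:loc}
In $K$, and modulo $O(\hbar^\infty)$, the function $\phi$ is $\hbar$-microlocalized in the set $\{|p-\tau|\le\frac12\max(\tau,\hbar^{1/5})\}$.
\end{lemm}

\begin{proof}
The symbol of $\hbar^2L-\tau$ is $p-\tau+O(\hbar)$. Where $|p-\tau|\gtrsim\hbar^{1/5}$, each derivative of $(p-\tau)^{-1}$ costs at most a factor $\hbar^{-1/5}$. The usual parametrix construction thus works in the class $S_{1/5}$ of~\cite[Ch.~4]{Zw}.
\end{proof}

We call a function \emph{negligible} if it is $O(\lambda^{-\infty})$ in every Sobolev space. We call a symbol, or a classical pseudodifferential operator, \emph{flat} if all its homogeneous components vanish to infinite order on $\Sigma$. If $\hbar\le\lambda^{-6/11}$, then $\tau\le\hbar^{1/6}$. Summing Lemma~\ref{l:loc} over dyadic values of $\hbar$, we get
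\begin{equation}\label{e:flat}
N\ge\lambda^{6/11}\ \text{ and }\ E\text{ flat}\quad\Longrightarrow\quad E\,\Theta(\Lambda/N)\phi\ \text{ is negligible.}
\end{equation}

\section{Normal form reduction}\label{s:nf}

\subsection{The quantum normal form}

The following is a global version, with control of the full symbol, of the normal form of~\cite{Me,CHT}. An identity \emph{on} a cone $\Gamma$ is meant modulo operators that are smoothing on $\Gamma$. We write $d$ for the homogeneous distance to $\Sigma$, and $\Psi^l$ for the classical operators of order $l$.

\begin{prop}\label{p:nf}
There are a conic neighborhood $\Gamma$ of $\Sigma$ and selfadjoint operators $\Omega,R,S\in\Psi^1$, with principal symbols $I,r,s$, such that:
\begin{enumerate}
\item the flow of $I$ is a circle action of period $\pi$ on $\Gamma$ which fixes $\Sigma$, and $I=p/\rho+O(d^3)$;
\item $r=\rho$ and $s=\pm Q\rho$ on $\Sigma^\pm$;
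\item on $\Gamma$, one has $e^{i\pi\Omega}=-1$ and $[\Omega,R]=[\Omega,S]=0$, and $L-R\Omega-S$ is flat.
\end{enumerate}
\end{prop}

\begin{proof}
We shrink $\Gamma$ finitely many times without further mention.

\emph{Step 1: the circle action.} On the symplectic normal bundle of $\Sigma$, the Hessian of $p/\rho$ is symplectically equivalent to $y^2+\eta^2$. It generates a rotation of period $\pi$. Transport this rotation to $\Gamma$ by a homogeneous tubular neighborhood and average the symplectic form under it. The averaged form agrees with the original one along $\Sigma$. Moser's argument, with the homogeneous primitive given by the fiberwise Poincar\'e lemma, conjugates the two forms by a homogeneous map tangent to the identity along $\Sigma$. We obtain a homogeneous symplectic circle action. Its Hamiltonian $I$, homogeneous of degree $1$, satisfies~(1).

\emph{Step 2: quantization.} We follow~\cite{CdV}. Let $\Omega_0$ be selfadjoint, with principal symbol $I$ and vanishing subprincipal symbol. On $\Gamma$, the Fourier integral operator $e^{i\pi\Omega_0}$ is pseudodifferential. Its principal symbol is unimodular and invariant under the circle action.

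This symbol equals $-1$ on $\Sigma$. Indeed, let $g$ be a coherent state at $z\in\Sigma$ which is a ground state of the Hessian of $I$. Then $\Omega_0g=g+O(\hbar^{1/2})$, so $e^{i\pi\Omega_0}g=-g+o(1)$.

The symbol is therefore $-e^{i\pi b_0}$, with $b_0$ real, invariant and zero on $\Sigma$. Set $\Omega_1:=\Omega_0-\Op(b_0)$, so that $-e^{i\pi\Omega_1}-1\in\Psi^{-1}$. If $-e^{i\pi\Omega_j}=1+i\pi B_j$ with $B_j\in\Psi^{-j}$, the principal symbol $b_j$ of $B_j$ is real and invariant, and $\Omega_{j+1}:=\Omega_j-\Op(b_j)$ gains one order. An asymptotic sum gives $\Omega$, with $e^{i\pi\Omega}=-1$ on $\Gamma$ and with subprincipal symbol vanishing on $\Sigma$.

\emph{Step 3: averaging.} As in~\cite{Bo}, let $\N^{l,j}$ be the space of operators in $\Psi^l$ whose component of order $l-i$ is $O(d^{j-2i})$ for every $i$. These spaces are preserved by conjugation by Fourier integral operators preserving $\Sigma$. The composition formula shows that the indices add under products, that $\N^{l-1,j-2}\subset\N^{l,j}$, and that
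$$[\N^{l,j},\N^{l',j'}]\subset\N^{l+l'-1,j+j'-2},\qquad[\N^{l,j},\Psi^{l'}]\subset\N^{l+l'-1,j-1}.$$
Set
$$\la A\ra:=\frac1\pi\int_0^\pi e^{it\Omega}Ae^{-it\Omega}dt,\qquad A^\flat:=\frac1\pi\int_0^\pi t\,e^{it\Omega}Ae^{-it\Omega}dt.$$
On $\Gamma$, the operator $\la A\ra$ commutes with $\Omega$, and $i[\Omega,A^\flat]=A-\la A\ra$. With $R_0:=\la\Op(\rho)\ra$ and $S_0:=\la\Op(f^2QH_1)\ra$, we have $L-R_0\Omega-S_0\in\N^{2,3}$.

Suppose that $G\in\N^{1,3}$ is selfadjoint and that $L_G:=e^{iG}Le^{-iG}$ satisfies $E:=L_G-\la L_G\ra\in\N^{2,j}$ for some $j\ge3$. This holds for $G=0$ and $j=3$. Let $G_j\in\N^{1,j}$ be the selfadjoint part of $R_0^{-1}E^\flat$. By Duhamel's formula and the rules above, we have modulo $\N^{2,j+1}$
$$L_{G+G_j}\equiv L_G+i[G_j,L]\equiv L_G+iR_0[G_j,\Omega]\equiv L_G-E.$$
Borel's lemma then provides $G$ such that $L_G-\la L_G\ra$ is flat.

The principal symbol of $\la L_G\ra$ is invariant and vanishes on $\Sigma$. By Whitney's theorem on even functions, it equals $Ir$ with $r$ smooth and invariant, and $r=\rho$ on $\Sigma$. Put $R:=\la\Op(r)\ra$ and $S:=\la L_G\ra-R\Omega$. On $\Gamma$, the operator $S$ is selfadjoint of order $1$, and its symbol on $\Sigma$ is the subprincipal symbol of $L$. Finally, we conjugate $\Omega$, $R$ and $S$ by $e^{-iG}$. The associated canonical map is tangent to the identity along $\Sigma$, so (1) and~(2) are preserved.
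\end{proof}

\subsection{Guiding center coordinates}\label{ss:gc}

An equivariant tubular neighborhood provides a map $\bq:\Gamma\to\M$ which is invariant under the circle action, is homogeneous of degree $0$, and equals the base projection on $\Sigma$. Since $D$ is trivial, it also provides a global polar angle $\theta$ on $\Gamma\setminus\Sigma$. Set $\iota:=I/r$. On each component of $\Gamma\setminus\Sigma$, the functions $(\bq,\iota,\theta)$ are coordinates modulo dilations. We use two facts.

\begin{itemize}
\item[(G1)] By Whitney's theorem, smooth invariant functions of degree $0$ are smooth functions of $(\bq,\iota)$ up to $\iota=0$. Hence, if $a$ is invariant and of degree $1$, then $d\bq(\mathsf H_a)$ is a family of vector fields on $\M$ depending smoothly on $\iota\ge0$. At $\iota=0$, it is the projection of the Hamiltonian field of $a|_\Sigma$.
\item[(G2)] Let $Z$ be a vector field transverse to $D$. If $\ell,\ell'$ are independent covectors annihilating $Z$, then the Poisson bracket of $\ell\circ d\bq$ and $\ell'\circ d\bq$ is nonzero on $\Gamma$, provided $\Gamma$ is small. Indeed, $d\bq$ vanishes on the symplectic normal bundle of $\Sigma$. On $\Sigma$, the bracket is therefore $\pm H_1^{-1}$ times the bivector dual to $d\alpha|_D$.
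\end{itemize}

\section{Test functions at the Ehrenfest scale}\label{s:test}

This section is purely classical. Let $Z$ generate an Anosov Reeb flow $\varphi^t$ on $\M$, with stable and unstable bundles $E^s$ and $E^u$. We refer to~\cite{FH} for standard facts on such flows. Let $Z_n$ be vector fields on $\mathcal Y:=\M\times\IR^2$ such that
\begin{equation}\label{e:model}
Z_n-(Z,0)\to0\quad\text{uniformly, with all derivatives.}
\end{equation}
Functions on $\M$ are viewed as functions on $\mathcal Y$. For $T$ large, set
$$w(q):=\frac1{2T}\log\big\|d\varphi^{2T}(\varphi^{-T}q)\big\|,$$
where $\|\cdot\|$ is the Hilbert--Schmidt norm. This smooth function is bounded above and below by positive constants independent of $T$. Since $\varphi^t$ preserves the contact form, reversing the flow changes $w$ only by $O(1/T)$.

\begin{defi}
Let $A\subset\M$ be compact and let $C\ge1$. An \emph{unstable $C$-trace} of $A$ is a set
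$$\big\{x\in[0,1]:\ \varphi^t\gamma(x)\in A\ \text{ for some }|t|\le C\big\},$$
where $\gamma$ is a monotone Lipschitz parametrization of a strong unstable segment, with speed in $[C^{-1},C]$. Stable traces are defined in the same way.
\end{defi}

\begin{prop}\label{p:test}
Let $T$ be large, $\eps\in(0,1]$, $a\in\mathcal C^\infty(\M,[0,1])$ and $\hbar_n\to0$. For $n$ large, there are functions $B_n,c_n$ on $\mathcal Y$, invariant under the translations of $\IR^2$ preserving $Z_n$, such that:
\begin{enumerate}
\item $Z_nB_n=c_n-wa$ and $0\le c_n\le(1+C/T)w$;
\item $|\nabla^lc_n|\le C_l\hbar_n^{-l/2}$ and $|\nabla^lB_n|\le C_l\hbar_n^{-l/2}|\log\hbar_n|$ for all $l\ge0$;
\item consider a blow-up of $c_n$ at points whose first component tends to $q$, and a linear form $\ell$ of norm $\asymp1$ with kernel $E^s(q)\oplus\IR Z(q)\oplus\IR^2$. Then the blow-up has the form $F(\sqrt\eps\,\ell(v))$. For every $j\in\IZ$, the set $\{x\in[0,1]:F(j+x)\neq0\}$ is contained in an unstable $C_T$-trace of $\supp a$.
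\end{enumerate}
The constant $C$ is independent of $T$, $\eps$ and $a$, and $C_T$ is independent of $\eps$ and $a$. The same statement holds, with the same $w$, for $-Z_n$ and stable traces.
\end{prop}

\subsection{Derivatives of the flow}

Let $\Phi^t$ be the flow of $Z_n$. By the persistence of dominated splittings~\cite{HPS}, for $n$ large there is an invariant splitting $T\mathcal Y=E_n^u\oplus E_n^{cs}$ converging uniformly to $E^u\oplus(E^s\oplus\IR Z\oplus\IR^2)$. Moreover, for some $\gamma_0>0$ independent of $n$, the differential $d\Phi^t$ expands the line $E_n^u$ by at least $C^{-1}e^{\gamma_0t}$ and has norm at most $Ce^{\gamma_0t/4}$ on $E_n^{cs}$. Thus $J(t,y):=\|d\Phi^t(y)\|$ is comparable to the expansion along $E_n^u$. For $t,t'\ge0$, we get
\begin{equation}\label{e:mult}
J(t+t',y)\asymp J(t,y)\,J(t',\Phi^ty),\qquad J(t,y)\ge C^{-1}e^{\gamma_0t}.
\end{equation}
Set $\sigma:=\log J$.

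\begin{lemm}\label{l:deriv}
For $t\ge0$ and $l\ge1$, one has $|\nabla^l\Phi^t|+|\nabla^l\sigma|\le C_lJ^l$. If $v\in E_n^{cs}$ is a unit vector, then $|d\Phi^tv|+|d\sigma(v)|\le CJ^{1/4}$.
\end{lemm}

\begin{proof}
For $l\ge2$, the covariant derivative $\nabla^l\Phi^t$ solves the linearized equation with a source term. This source is a sum of products of lower derivatives of $\Phi^t$, of total order at most $l$, with bounded coefficients. By induction, Duhamel's formula and~\eqref{e:mult},
$$|\nabla^l\Phi^t|\le C_l\int_0^t\frac{J(t)}{J(s)}\,J(s)^l\,ds\le C_lJ(t)^l.$$
The source for $\nabla^2\Phi^t(v,\cdot)$ is bounded by $C|d\Phi^sv|J(s)\le CJ(s)^{5/4}$. Hence $|\nabla^2\Phi^t(v,\cdot)|\le CJ(t)^{5/4}$. The bounds on $\sigma=\log\|d\Phi^t\|$ follow by the chain rule.
\end{proof}

\subsection{Proof of Proposition~\ref{p:test}}

We first average the clock $\sigma$ over both ends of the orbit segment:
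$$\overline\sigma(t,y):=\frac1{4T^2}\int_{-T}^T\int_{-T}^T\sigma(t+s'-s,\Phi^sy)\,ds\,ds'.$$
Then $\overline\sigma=\sigma+O_T(1)$, and $\overline\sigma$ satisfies the bounds of Lemma~\ref{l:deriv} with constants depending on $T$. Integrating in $s$, we find
\begin{equation}\label{e:clock0}
(\partial_t-Z_n)\overline\sigma=\frac1{4T^2}\int_{-T}^T\big(\sigma(t+s'+T,\Phi^{-T}y)-\sigma(t+s'-T,\Phi^Ty)\big)ds'.
\end{equation}
There is a similar formula for $\partial_t\overline\sigma$, obtained by integrating in $s'$. By~\eqref{e:mult} and~\eqref{e:model}, for $t\ge2T$ and $n$ large,
\begin{equation}\label{e:clock}
(\partial_t-Z_n)\overline\sigma(t,y)=w(y)+O(1/T),\qquad\partial_t\overline\sigma(t,y)=w(\Phi^ty)+O(1/T).
\end{equation}
Only these two estimates involve $w$, so the proof applies equally to $-Z_n$.

Define $\sigma_*$ by $e^{\sigma_*}=(\eps/\hbar_n)^{1/2}$, and set
\begin{align*}
B_n(y)&:=\int_0^\infty\big(1-\Theta(\overline\sigma-\sigma_*)\big)\,(wa)(\Phi^ty)\,dt,\\
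c_n(y)&:=\int_0^\infty\Theta'(\overline\sigma-\sigma_*)\,\big((\partial_t-Z_n)\overline\sigma\big)\,(wa)(\Phi^ty)\,dt.
\end{align*}
An integration by parts in $t$ gives $Z_nB_n=c_n-wa$. By~\eqref{e:clock},
$$0\le c_n\le(1+C/T)\,w(y)\int\Theta'(\overline\sigma-\sigma_*)\,\partial_t\overline\sigma\,dt=(1+C/T)\,w(y).$$
This proves~(1).

Both integrands are supported where $J\le C_Te^{\sigma_*}$. The time interval has length $O(|\log\hbar_n|)$ for $B_n$ and $O(1)$ for $c_n$. Hence (2) follows from Lemma~\ref{l:deriv} and~\eqref{e:clock0}.

The same lemma shows that the derivative of $c_n$ along a unit vector of $E_n^{cs}$ is $O(e^{\sigma_*/4})=o(\hbar_n^{-1/2})$. As $E_n^{cs}$ converges uniformly to a continuous bundle, every blow-up is constant along $\ker\ell$. It is thus of the form $F(\sqrt\eps\,\ell)$, where
$$F(x)=\lim c_n\big(y_n+e^{-\sigma_*}xe\big),\qquad e\in E^u(q),\quad\ell(e)=1.$$

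Fix $j$ and consider the segment $y_n(x):=y_n+e^{-\sigma_*}(j+x)e$, for $x\in[0,1]$. Choose $t_n$ with $J(t_n,y_n(0))=\eta e^{\sigma_*}$, where $\eta$ is a small constant. By Lemma~\ref{l:deriv}, the function $1/J(t_n,\cdot)$ is $C$-Lipschitz. Therefore $J(t_n,\cdot)\asymp e^{\sigma_*}$ on the whole segment. The curves $x\mapsto\Phi^{t_n}y_n(x)$ then have bounded second derivatives and speed $\asymp1$, and their tangent vectors lie in $E_n^u$ up to $o(1)$. Along a subsequence, their projections on $\M$ converge to a parametrized unstable segment $\gamma$.

Suppose that $F(j+x)\neq0$. For $n$ large, there is a time $t$ with $\overline\sigma(t,y_n(x))-\sigma_*\in[1,2]$ and $a(\Phi^ty_n(x))\neq0$. By~\eqref{e:mult}, $|t-t_n|\le C_T$. In the limit, $x$ belongs to the trace of $\supp a$ along $\gamma$. This proves~(3).\qed

\section{An uncertainty inequality for admissible measures}\label{s:unc}

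From now on, $K\subset\Gamma$ is a fixed compact neighborhood of $\Sigma\cap\{C_0^{-1}\le\rho\le C_0\}$, where $C_0$ is large and depends only on the operator. The map $\bq$ is the one of \S\ref{ss:gc} for the parameter $\lambda_0$.

\begin{defi}\label{d:adm}
A sequence $(u_n,\hbar_n)$, with $\|u_n\|=1$ and $\hbar_n\to0$, is \emph{$Z$-admissible with limit $m$} if there are cutoffs $\vartheta_n\in S_{1/2}$ with values in $[0,1]$, maps $\Pi_n=(\bq_n,\zeta_n)$ from a neighborhood of $\supp\vartheta_n$ to $\M\times(\IR^2/\mathbb G_n)$, and vector fields $Z_n$ such that:
\begin{enumerate}[(A.1)]
\item $Z_n$ satisfies~\eqref{e:model}, and $\mathbb G_n$ is a discrete group of translations preserving $Z_n$;
\item $\hbar_n^{1/2}d\vartheta_n\to0$ uniformly, $\bq_n\to\bq$ in $\mathcal C^\infty$ and, on $\supp\vartheta_n$, one has $d\zeta_n\to0$ uniformly and $|\nabla^l\zeta_n|\le C_l\hbar_n^{(1-l)/2}$ for $l\ge1$;
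\item $|u_n|^2\to m$ and, with $\omega_n(b):=\la\Op(\vartheta_n\,b\circ\Pi_n)u_n,u_n\ra$, one has $\omega_n(a)\to\int a\,dm$ for every $a\in\mathcal C^\infty(\M)$;
\item $\omega_n(Z_nB_n)\to0$ whenever $B_n$ is $\mathbb G_n$-invariant and $|\nabla^lB_n|\le C_l\hbar_n^{-l/2}|\log\hbar_n|$ for all $l\ge0$.
\end{enumerate}
We denote by $\Cone(Z)$ the weakly closed convex cone generated by these limits, and we call its elements \emph{admissible measures}.
\end{defi}

Taking $B_n$ independent of $n$ shows that admissible measures are $\varphi^t$-invariant. Note also that $Z_n$ can be replaced by $-Z_n$ in (A.4).

Let $\F_\eps$ be the unitary Fourier transform on $\IR$ with Planck constant $\eps$, and write $\E(\eps):=\E+[-\eps,\eps]$. For compact sets $A_\pm\subset\M$, define
$$\kappa(A_+,A_-,\eps):=\sup\big\|\one_{\E_+(2\eps)}\F_\eps\one_{\E_-(2\eps)}\big\|_{L^2\to L^2},$$
where $\E_+$ runs over the unstable $C_T$-traces of $A_+$ and $\E_-$ over the stable $C_T$-traces of $A_-$.

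\begin{prop}\label{p:unc}
There is $C>0$ such that, for all $m\in\Cone(Z)$, all large $T$, all $\eps\in(0,1]$ and all compact sets $A_\pm$,
$$\int_{A_+}w\,dm+\int_{A_-}w\,dm\le\Big(1+\frac CT\Big)\big(1+C\kappa(A_+,A_-,\eps)\big)\int_\M w\,dm.$$
\end{prop}

The proof uses a reduction to bounded sets.

\begin{lemm}\label{l:bounded}
For Borel sets $U_\pm\subset\IR$ and $\eps\in(0,1]$, setting $U_{\pm,j}:=U_\pm\cap[j,j+1]$, one has
$$\|\one_{U_+}\F_\eps\one_{U_-}\|\le C\sup_{j,j'\in\IZ}\|\one_{U_{+,j}(\eps)}\F_\eps\one_{U_{-,j'}(\eps)}\|.$$
\end{lemm}

\begin{proof}
Take a Schwartz function $g$ with $|g|\ge1$ on $[0,1]$ and $\supp\hat g\subset[-1,1]$. If $\F_\eps^{-1}u$ is supported in $U_-$, then $\F_\eps^{-1}(g(\cdot-j)u)$ is supported in $U_-(\eps)$. Hence
$$\|\one_{U_+}u\|^2\le\sum_j\|\one_{U_{+,j}}g(\cdot-j)u\|^2\le C\sup_j\|\one_{U_{+,j}}\F_\eps\one_{U_-(\eps)}\|^2\,\|u\|^2.$$
Apply the same argument to the adjoint. To conclude, note that $U_-(\eps)\cap[j,j+1]$ is covered by three of the sets $U_{-,j'}(\eps)$.
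\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:unc}]
Choose $a_\pm\in\mathcal C^\infty(\M,[0,1])$ equal to $1$ on $A_\pm$. If their supports are close enough to $A_\pm$, then every trace of $\supp a_\pm$ lies in the $\eps$-neighborhood of a trace of $A_\pm$. This follows from the compactness of the set of curves $\gamma$. Write $\kappa:=\kappa(A_+,A_-,\eps)$ and $M:=(1+C/T)(1+C\kappa)$. It suffices to prove
\begin{equation}\label{e:smooth}
\int w\,(a_++a_--M)\,dm\le0.
\end{equation}
This inequality defines a closed convex cone, so we may assume that $m$ is the limit of an admissible sequence.

Apply Proposition~\ref{p:test} to $(Z_n,a_+)$ and to $(-Z_n,a_-)$, and call $c_n^\pm$ the resulting functions. By (A.3) and (A.4),
\begin{equation}\label{e:transport}
\omega_n(c_n^\pm)\to\int wa_\pm\,dm.
\end{equation}
By (A.2), the symbol $\vartheta_n\,(c_n^++c_n^--Mw)\circ\Pi_n$ belongs to $S_{1/2}$. Each of its nonzero blow-ups, taken at a point $z\in K$ with $q=\bq(z)$, is a positive multiple of
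$$F_+(\sqrt\eps\,\ell_+\circ d\bq)+F_-(\sqrt\eps\,\ell_-\circ d\bq)-Mw(q).$$
Here $\ker\ell_+=E^s\oplus\IR Z$, $\ker\ell_-=E^u\oplus\IR Z$ and $0\le F_\pm\le(1+C/T)w(q)$.

By (G2), we can choose $\ell_\pm$ of norm $\asymp1$ so that the bracket of $\ell_+\circ d\bq$ and $\ell_-\circ d\bq$ has the value it takes on the pair $(x,\xi)$. By metaplectic covariance, the Weyl quantization of the blow-up is then unitarily equivalent to a positive multiple of $F_+(x)+F_-(\eps D_x)-Mw(q)$, tensored with an identity.

Let $U_\pm:=\{F_\pm\neq0\}$. Two orthogonal projections satisfy $P+P'\le1+\|PP'\|$. Hence
$$F_+(x)+F_-(\eps D_x)\le(1+C/T)\,w(q)\,\big(1+\|\one_{U_+}\F_\eps\one_{U_-}\|\big).$$
The last norm is at most $C\kappa$. This follows from Lemma~\ref{l:bounded} and Proposition~\ref{p:test}(3), since such norms are unchanged by translating the sets. Lemma~\ref{l:blowup} now gives $\limsup\omega_n(c_n^++c_n^--Mw)\le0$. Together with~\eqref{e:transport}, this is~\eqref{e:smooth}.
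\end{proof}

\section{Reduction to admissible sequences}\label{s:red}

Let $Z_k^\pm$ and $\overline Z$ be the Reeb fields of $\alpha_k^\pm$ and $\overline\alpha$. The goal of this section is the following.

\begin{prop}\label{p:adm}
One has $(\lambda_0-W)\nu^\pm_{k,\infty}\in\Cone(Z_k^\pm)$ and $(\lambda_0-W)\overline\nu^\sharp\in\Cone(\overline Z)$. Under~{\rm(I)}, one also has $(\lambda_0-W)\overline\nu_\infty\in\Cone(\overline Z)$.
\end{prop}

We shall use the following summation principle. Suppose that $m=\lim_h\sum_j|u_{h,j}|^2$ and that every sequence $u_{h,j_h}/\|u_{h,j_h}\|$ has a $Z$-admissible subsequence. Then $m\in\Cone(Z)$. Indeed, if a continuous function $a$ has nonpositive integral against every element of $\Cone(Z)$, then $\int a|u_{h,j}|^2\le o(1)\|u_{h,j}\|^2$ uniformly in $j$, and one concludes by the Hahn--Banach theorem. Discarding terms of total squared norm $o(1)$ does not change $m$.

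By the pigeonhole principle, we can choose $N=N_h\in[\lambda^{6/11},\lambda^{5/9}]$ such that
\begin{equation}\label{e:gap}
\big\|\one_{[N/|\log h|,\,N|\log h|]}(\Lambda)\phi\big\|\to0.
\end{equation}
We treat separately the frequencies above and below $N$. By Lemma~\ref{l:loc}, the part of $\phi$ at frequencies $\gg h^{-1}$ splits into two pieces, microlocalized near $\Sigma^+$ and near $\Sigma^-$. They do not interact in the limit. We fix a sign and work with the corresponding piece, without changing the notation.

\subsection{High frequencies: one Landau level at a time}\label{ss:high}

Set $v:=\Theta(\Lambda/N)\phi$ and, for $k\in\IZ$,
$$u_k:=\frac1\pi\int_0^\pi e^{it(\Omega-2k-1)}v\,dt.$$
By Parseval's identity, for every bounded operator $A$,
\begin{equation}\label{e:parseval}
\sum_{k\in\IZ}\la Au_k,u_k\ra=\frac1\pi\int_0^\pi\la e^{-it\Omega}Ae^{it\Omega}v,v\ra\,dt.
\end{equation}
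The function $v$ concentrates on $\Sigma$, which is fixed by the flow of $I$. By Egorov's theorem, $\sum|u_k|^2$ and $|v|^2$ therefore have the same limit. By~\eqref{e:gap}, the frequencies $\le CN$ carry a total mass $o(1)$ in the family $(u_k)$, for each fixed $C$.

By~\eqref{e:flat} and Proposition~\ref{p:nf}, the function $(\Omega-2k-1)u_k=\frac i\pi(e^{i\pi\Omega}+1)v$ is negligible, uniformly in $k$. Set $R_k:=R+S/(2k+1)$. The same two statements give
\begin{equation}\label{e:levelk}
\Big(R_k-\frac\lambda{2k+1}\Big)u_k=\frac{g_k}{2k+1}.
\end{equation}
Here $g_k$ is, up to a negligible term, the average of $e^{it(\Omega-2k-1)}(L-\lambda)v$. It is thus uniformly negligible outside the frequencies $\asymp N$.

Since $\|Q\|_{\mathcal C^0}<1$, the principal symbol $r_k$ of $R_k$ is $\asymp|\xi|$ on $\Gamma$, uniformly in $k$. Put $\hbar_k:=(2k+1)/\lambda$. By ellipticity in~\eqref{e:levelk}, $u_k$ is microlocalized at frequencies $\lesssim N$ and, when $k\ge0$, at frequencies $\asymp\hbar_k^{-1}$. The errors are $O(\lambda^{-\infty})$ and square summable in $k$.

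Up to a total mass $o(1)$, we may therefore do the following. We keep only the indices $k\ge0$ with $\hbar_k^{-1}\ge CN$, for $C$ large. We cut off each $u_k$ to the frequencies $\asymp\hbar_k^{-1}$. We discard the terms of norm less than $\lambda^{-2}$. After normalization, each remaining function $u$ satisfies, with $\hbar=\hbar_k$ and $\tau=\hbar^2\lambda=(2k+1)\hbar\le\hbar^{1/6}$,
\begin{equation}\label{e:joint}
(\hbar R_k-1)u=O(\hbar^\infty),\qquad(\hbar\Omega-\tau\hbar R_k)u=O(\hbar^\infty).
\end{equation}
For fixed $k$, these equations localize $u_k$ on the level~\eqref{e:level}. The levels are disjoint and tend to the zero section as $k\to\infty$. Hence $|u_k|^2\to(\lambda_0-W)\nu^\pm_{k,\infty}$.

We now check admissibility along any sequence of indices $k=k_n$ which is constant or tends to infinity. By (G1), used with $I/r_k$ in place of $\iota$, we can write $d\bq(\mathsf H_{r_k})=Z_{k,I/r_k}$. The family of vector fields $Z_{k,t}$ is smooth in $t\ge0$, uniformly in $k$. Take $Z_n:=\pm(Z_{k,\tau},0)$ and $\zeta_n:=0$. Let $\vartheta_n=\vartheta$ be a fixed cutoff equal to $1$ near the microsupport of $u$. By Proposition~\ref{p:nf}(2), $Z_n$ converges to $Z_k^\pm$ if $k$ is constant and to $\overline Z$ if $k\to\infty$. Since $u$ concentrates on $\Sigma$, properties (A.1)--(A.3) hold.

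Let $B_n$ be as in (A.4), restricted to $\M\times\{0\}$. By Taylor's formula, on $K$,
$$\mathsf H_{r_k}(B_n\circ\bq)=\pm(Z_nB_n)\circ\bq+(I-\tau r_k)\,b,\qquad\vartheta b\in\hbar^{-1/2}|\log\hbar|\,S_{1/2}.$$
Apply the first formula of Lemma~\ref{l:calculus} to $\hbar R_k-1$ and $\vartheta B_n\circ\bq$. Apply the second one to $\hbar\Omega-\tau\hbar R_k$ and $\vartheta b$. The term containing $d\vartheta$ contributes $O(\hbar^\infty)$. By~\eqref{e:joint}, we get $\omega_n(Z_nB_n)=O(\hbar^{1/2}|\log\hbar|)$, which is (A.4).

\subsection{Low frequencies: the full geodesic flow}\label{ss:low}

Let $b_h:=|\log h|^\delta$ for a fixed $\delta>0$, and let $\sr:=r$. Under~(I), we may instead let $b_h$ be any sequence tending to infinity, and let $\sr$ be the first integral, normalized to equal $\rho$ on $\Sigma$. Since $p-Ir$ is flat, $\{p,\sr\}$ is flat in the first case. It is zero in the second.

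In both cases, $\sr$ is invariant under the circle action modulo a flat function. To see this, let $\sr'$ be $\sr$ minus its average. Then $r\,\mathsf H_I\sr'=-I\,\mathsf H_r\sr'$ modulo a flat term. As $\mathsf H_r$ is tangent to $\Sigma$ and $\sr'$ has mean zero, $\sr'=O(d^j)$ implies $\sr'=O(d^{j+2})$.

\subsubsection{Dyadic quasimodes}

Let $\mathcal R\in\Psi^1$ be positive and elliptic, with principal symbol $\sr$ near $\Sigma$. Choose $\varsigma\in\mathcal C_c^\infty((\frac12,2))$ with $\sum_j\varsigma(2^{-j}\cdot)^2=1$ on $(0,\infty)$, and set
$$u_j:=\varsigma(\hbar\mathcal R)\phi,\qquad\hbar=2^{-j},\qquad b_h/h\le2^j\le N.$$
In this range, $\hbar^{1/5}\le\tau\le b_h^{-2}$. Since $[\varsigma(\hbar\mathcal R),a]=O(\hbar)$ for $a\in\mathcal C^\infty(\M)$, the sum $\sum|u_j|^2$ has the same limit as the mass of $\phi$ in this range of frequencies.

By Lemma~\ref{l:loc}, $u_j$ is microlocalized in $\{\tau/2\le p\le3\tau/2\}$. The symbol of $[\hbar^2L,\varsigma(\hbar\mathcal R)]$ is $-i\hbar\,\varsigma'(\sr)\{p,\sr\}+O(\hbar^2)$. Therefore
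$$\|(\hbar^2L-\tau)u_j\|\le C\big(\hbar\,e(\tau)+\hbar^2\big)n_j,\qquad n_j:=\|\one_{[1/4,4]}(\hbar\mathcal R)\phi\|+\hbar.$$
Here $e(\tau)=O(\tau^\infty)$ in general, and $e=0$ under~(I). In both cases,
\begin{equation}\label{e:threshold}
\eta_h:=\sup_j\ |\log\hbar|\,\frac{e(\tau)+\hbar}{\tau}\longrightarrow0.
\end{equation}
It is to absorb such flat terms against $|\log\hbar|$ that the logarithmic threshold is needed.

As $\sum n_j^2\le C$, we may discard the indices with $\|u_j\|\le\eta_h^{1/2}n_j$. After normalization, each remaining function $u$ is still microlocalized as above modulo $O(\hbar^\infty)$, and it satisfies
\begin{equation}\label{e:quasi}
\|(\hbar^2L-\tau)u\|=o\big(\hbar\tau/|\log\hbar|\big).
\end{equation}
Take any sequence of such functions. Set $\vartheta_n:=\varsigma_1(\sr)\varsigma_1(p/\tau)$ on the relevant component of $\Gamma$, where $\varsigma_1\in\mathcal C_c^\infty((0,\infty),[0,1])$ equals $1$ on $[\frac14,4]$.

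\subsubsection{Rescaling the center directions}

The vector field $\mathcal X:=\pm\,\sr\,p^{-1}\mathsf H_p$ is homogeneous of degree $0$. Modulo flat terms, it equals $\pm(\sr/r)(\mathsf H_r+\iota^{-1}\mathsf H_I)$, with $\sr$ invariant. By (G1), it reads in the coordinates $(\bq,\iota,\theta)$
$$\mathcal X=Z'_\iota+g(\bq,\iota)\,\partial_\theta+\mathcal X'.$$
Here $Z'_\iota$ is a family of vector fields on $\M$, smooth up to $\iota=0$, which we extend smoothly to $\iota<0$. The field $Z'_0$ tends to $\overline Z$ as $\lambda_h\to\lambda_0$. Each derivative of $g$ is bounded by a power of $\iota^{-1}$. The coefficients of $\mathcal X'$ are $O(\iota^\infty)$ with all their derivatives.

On $\supp\vartheta_n$, one has $\iota\asymp\tau$. Define
$$\zeta_n=(\iota',\theta'):=\big(\tau^{-1/4}\iota,\ \tau^{M_n}\theta\big)\in\IR\times\big(\IR/2\pi\tau^{M_n}\IZ\big),$$
where $M_n\to\infty$ will be chosen below. Since $|d\iota|=O(\tau^{1/2})$, $|\nabla^l\theta|=O(\tau^{-l/2})$ and $\tau\ge\hbar^{1/5}$, property (A.2) holds. So does (A.3), because $u$ concentrates on $\Sigma$ and $\vartheta_n=1$ on its microsupport.

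Let $\varsigma_2\in\mathcal C_c^\infty(\IR)$ equal $1$ near $0$, and let $\varsigma_3\in\mathcal C_c^\infty((0,\infty))$ equal $1$ on a large interval. In the coordinates $(\bq,\iota',\theta')$, set
$$Z_n:=Z'_0+\varsigma_2(\iota')\,(Z'_\iota-Z'_0)+\varsigma_3(\iota/\tau)\,\big(g\,\partial_\theta+\mathcal X'\big).$$
This field coincides with $\mathcal X$ on the image of $\supp\vartheta_n$. We check that the last two terms tend to $0$ with all derivatives.
\begin{itemize}
\item The term $\varsigma_2(\iota')(Z'_\iota-Z'_0)$ is $O(\tau^{1/4})$ in every $\mathcal C^l$ norm.
\item Since $g\,\partial_\theta=\tau^{M_n}g\,\partial_{\theta'}$, its contribution is $O(\tau^{M_n-C_l})$ in $\mathcal C^l$.
\item The contribution of $\mathcal X'$ is $O(\tau^\infty)\,\tau^{-lM_n}$ in $\mathcal C^l$. It tends to $0$ for every $l$ if $M_n\to\infty$ slowly enough.
\end{itemize}
This proves (A.1) with $Z=\overline Z$.

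\subsubsection{The commutator}

Let $B_n$ be as in (A.4), and set
$$b:=\vartheta_n\,\sr\,p^{-1}B_n\circ\Pi_n\in\tau^{-1}|\log\hbar|\,S_{1/2}.$$
By Lemma~\ref{l:calculus} and~\eqref{e:quasi},
$$\la\Op(\mathsf H_pb)u,u\ra=o(1)+O\big(\hbar^{1/2}\tau^{-1}|\log\hbar|\big)=o(1).$$
On the other hand,
$$\mathsf H_pb=\pm\vartheta_n(Z_nB_n)\circ\Pi_n+\vartheta_n\frac{\{p,\sr\}}p\,B_n\circ\Pi_n+(\mathsf H_p\vartheta_n)\frac\sr p\,B_n\circ\Pi_n.$$
The second term tends to $0$ in $S_{1/2}$, for the same reason as in~\eqref{e:threshold}. The third one is supported away from the microsupport of $u$ and contributes $O(\hbar^\infty)$. This proves (A.4).

\subsection{Proof of Proposition~\ref{p:adm}}

The claim on $\nu^\pm_{k,\infty}$ follows from \S\ref{ss:high} with $k$ fixed. Next, choose $k_h\to\infty$ so slowly that $\sum_{k\le k_h}|u_k|^2$ tends to $(\lambda_0-W)\sum_k\nu^\pm_{k,\infty}$. Consider the family made of the $u_k$ with $k>k_h$ and of the dyadic pieces $u_j$, for both signs. By the summation principle, the limit of its total mass belongs to $\Cone(\overline Z)$. As $\delta\to0$, these limits increase to $(\lambda_0-W)\overline\nu^\sharp$, and the cone is closed. Under~(I), we let $b_h\to\infty$ slowly enough, and the limit is $(\lambda_0-W)\overline\nu_\infty$.\qed

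\section{Summary of the properties of the limit measures}\label{s:summary}

Let $m$ be invariant under the Anosov Reeb flow $\varphi^t$. Denote by $\mathfrak h(q)$ the entropy of the ergodic component of $q$, and set
$$\mathfrak d:=\mathfrak h/\chi,\qquad d\widetilde m:=\chi\,dm.$$
By Ruelle's inequality, $0\le\mathfrak d\le1$. Moreover, $\mathfrak d=1$ exactly when the ergodic component is the normalized contact volume~\cite{BR}.

\begin{theo}\label{t:precise}
Let $m\in\Cone(Z)$. In particular, $m$ can be any of the measures of Theorem~\ref{t:main}. Then:
\begin{enumerate}
\item every closed invariant set $A\neq\M$ satisfies $\widetilde m(A)\le\frac12\widetilde m(\M)$;
\item for every $t\in[0,1]$, one has $\widetilde m(\mathfrak d\le t)\le\widetilde m(\mathfrak d\ge1-t)$.
\end{enumerate}
\end{theo}

For $t=0$, the second item says that, for $\widetilde m$, the zero entropy components weigh no more than the component along the contact volume.

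We recall the fractal uncertainty principle. A set is \emph{$\eta$-porous} on a range of scales if every interval whose length is in this range contains a subinterval of relative length $\eta$ disjoint from the set.

\begin{theo}[{\cite[Th.~4]{BD}, see also~\cite[\S2.3]{Dy}}]\label{t:fup}
For every $\eta>0$, there are $C,\beta_0>0$ such that $\|\one_{\E_+}\F_\eps\one_{\E_-}\|\le C\eps^{\beta_0}$ for all $\eps\in(0,1]$ and all closed sets $\E_\pm\subset[0,1]$ which are $\eta$-porous on the scales $\eps$ to $1$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{t:precise}]
We may assume that $m(\M)=1$. Let $J_t^u$ be the unstable Jacobian. Then $w=\frac1{2T}\log J^u_{2T}\circ\varphi^{-T}+O(1/T)$. For every invariant Borel set $F$, Birkhoff's theorem gives
\begin{equation}\label{e:weight}
\int_Fw\,dm=\widetilde m(F)+O(1/T).
\end{equation}

(1) The flow is transitive, since it is Anosov and preserves a volume. By the local product structure, every nontrivial unstable segment contains a point with dense forward orbit. No such segment is therefore contained in $A$. By compactness, every unstable segment of length $1$ contains a subsegment of fixed length which is disjoint from $A$. A shorter segment can be pushed forward until it has length $1$, with bounded distortion.

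As $A$ is invariant, all its unstable $C_T$-traces are thus $\eta$-porous on the scales $0$ to $1$, for some $\eta=\eta(T,A)>0$. The same holds for the stable traces. For such a set $\E$, the neighborhood $\E(2\eps)$ is covered by $O(1/\eta)$ translates of $\E(\eta\eps/3)$, and the latter is $\eta/3$-porous on the scales $\eps$ to $1$. By Theorem~\ref{t:fup}, $\kappa(A,A,\eps)\to0$ as $\eps\to0$. We apply Proposition~\ref{p:unc} with $A_\pm=A$ and let $\eps\to0$. Then we let $T\to\infty$ and use~\eqref{e:weight}.

(2) Let $t_\pm\ge0$ and $\eta>0$ satisfy $t_++t_-+2\eta<1$, and set $F_\pm:=\{\mathfrak d\le t_\pm\}$. Fix a finite partition $\mathcal P$ of small diameter. Let $\mathcal P_n(q)$ be the cylinder of length $n$ containing $q$, for the map $\varphi^1$. By the Shannon--McMillan--Breiman and Birkhoff theorems, for almost every $q$,
$$\lim_n-\frac1n\log m(\mathcal P_n(q))\le\mathfrak h(q),\qquad\lim_n\frac1n\log J_n^u(q)=\chi(q).$$
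Let $n(q)\le C|\log\eps|$ be the first integer with $J^u_{n(q)}(q)\ge\eps^{-1}$. Then $m(\mathcal P_{n(q)}(q))\ge\eps^{t_++\eta}$ for all $q\in F_+$ outside a set whose measure tends to $0$ with $\eps$. There are at most $C|\log\eps|\eps^{-t_+-\eta}$ cylinders of this kind. Let $A_+$ be the union of their closures.

Each trace of one of these closed cylinders is covered by $O_T(1)$ intervals of length $O_T(\eps)$. To see this, cut $[0,1]\times[-C_T,C_T]$ into $O_T(1)$ small squares. Suppose that $(x,t)$ and $(x',t')$ lie in the same square and that $\varphi^t\gamma(x)$ and $\varphi^{t'}\gamma(x')$ belong to the cylinder. Then $\varphi^t\gamma(x)$ and $\varphi^t\gamma(x')$ lie on one local unstable leaf, and their orbits stay close to that of $q$ up to the time $n(q)$. Bounded distortion gives $|x-x'|=O_T(\eps)$.

Define $A_-$ in the same way, from $F_-$ and the reversed flow. The traces of $A_\pm$ then satisfy $|\E_\pm(2\eps)|=O_T(|\log\eps|\,\eps^{1-t_\pm-\eta})$. Bounding the operator norm by the Hilbert--Schmidt norm, we find
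$$\kappa(A_+,A_-,\eps)=O_T\big(|\log\eps|\,\eps^{(1-t_+-t_--2\eta)/2}\big)\longrightarrow0.$$
Proposition~\ref{p:unc} and~\eqref{e:weight} give $\widetilde m(F_+)+\widetilde m(F_-)\le\widetilde m(\M)$. For $t<1$, take $t_+=t$ and let $t_-$ increase to $1-t$. The case $t=1$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:adm}, $m$ belongs to $\Cone(Z)$, where $Z$ is the Reeb field of $\beta$. When $Q\equiv0$, all the cones coincide, so they also contain the sum of the components.

The probability measures of $\Cone(Z)$ form a compact set. If the infimum of $m(\cO)$ over this set were $0$, it would contain a measure with $m(\cO)=0$. The support of this measure would be a closed invariant set different from $\M$, contradicting Theorem~\ref{t:precise}(1). This proves~(1).

Integrating Theorem~\ref{t:precise}(2) over $t\in[0,1]$ gives $\int(1-\mathfrak d)\,d\widetilde m\le\int\mathfrak d\,d\widetilde m$. Since $\int\mathfrak d\,d\widetilde m=\int\mathfrak h\,dm=m(\M)\,h_{\rm KS}(m_1)$, this is~(2).
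\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:control}]
Take $Q=W=0$ and $h=\lambda^{-1/2}$. Along any sequence of eigenfunctions satisfying the hypothesis, $\nu^\sharp(\M)\ge\frac34$. Hence $\liminf\|\psi\|^2_{L^2(\cO)}\ge\nu^\sharp(\cO)\ge\frac34c_\cO$. The first claim follows with $c^2=c_\cO/2$.

Under~(I), the same argument with $\nu_\infty$ shows that $(\log\lambda)^\delta$ can be replaced by a large constant. Otherwise, there would be a sequence of counterexamples along which this constant tends to infinity, and it would have $\nu_\infty(\M)\ge\frac34$.

Finally, an orthonormal family satisfies $\sum_j\|\one_{\{\Lambda\le N\}}\psi_j\|^2\le\operatorname{rank}\one_{\{\Lambda\le N\}}=O(N^3)$. This gives the two counting estimates.
\end{proof}

\section{The case of hyperbolic surfaces}\label{s:hyp}

Let $M$ be a compact oriented hyperbolic surface, let $\M=SM$ and let $W\equiv0$. The Casimir operator $\mathcal C:=-X^2-X_\perp^2+V^2$ commutes with $X$, $X_\perp$ and $V$. Its symbol $H_1^2+H_2^2-H_3^2$ equals $H_1^2$ on $\Sigma$, so its square root satisfies~(I). Theorem~\ref{t:main} thus applies to $\overline\nu_\infty$ and, when $Q\equiv0$, to the whole of $\nu_\infty$.

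We now show that the bound $O(\lambda^{3/2})$ of Corollary~\ref{c:control} is attained. The mechanism is the high multiplicity of the discrete series. It also causes the concentration of low energy magnetic eigenfunctions, see~\cite{CL}.

\begin{prop}\label{p:sharp}
Let $\cO\subset SM$ be an open set whose projection is not dense in $M$. There is an orthonormal sequence of eigenfunctions of $-\Delta_{\rm sR}$ along which $\|\psi\|_{L^2(\cO)}\to0$, and which contains $\gtrsim\lambda^{3/2}$ elements with eigenvalue at most $\lambda$, for all large $\lambda$.
\end{prop}

\begin{proof}
Let $\mathcal H_n$ be the space of holomorphic $n$-differentials. Let $\mathcal D_n$ be the discrete series representation of $\mathrm{PSL}_2(\IR)$ with orthonormal basis $(e_j)_{j\ge0}$, where $e_j$ has weight $n+j$ under $V$. For $n\ge2$, the spaces $\mathcal D_n\otimes\mathcal H_n$ are mutually orthogonal subspaces of $L^2(SM)$. The operator $\Delta_{\rm sR}$ acts on the first factor, $\mathcal C=-n(n-1)$ on $\mathcal D_n$, and $e_0\otimes g$ is the lift of $g$ to $SM$.

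Fix a disc $U\subset M$ at positive distance from the projection of $\cO$. There are $\gtrsim n$ orthonormal elements $g\in\mathcal H_n$ that are $O(n^{-\infty})$ outside $U$. Indeed, take a Toeplitz operator whose symbol is supported in $U$ and has maximum $1$, and consider its eigenvectors with eigenvalue at least $\frac12$. The claim follows from the Szeg\H{o} limit theorem and the off-diagonal decay of the Bergman kernel~\cite{BG}.

Fix a small $\eta>0$. We have $-\Delta_{\rm sR}\le\mathcal C-2V^2$, and the right-hand side is at most $(1+7\eta)n^2$ on the span of $(e_j)_{j\le\eta n}$ for $n$ large. By the min-max principle, $-\Delta_{\rm sR}$ has at least $\eta n$ orthonormal eigenvectors $v\in\mathcal D_n$ with eigenvalue at most $(1+7\eta)n^2$. The functions $\psi=v\otimes g$ are orthonormal eigenfunctions, and there are $\gtrsim n^2$ of them for each $n$. Summing over $n\le\frac12\sqrt\lambda$ gives the announced number.

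It remains to localize them. Each $\psi$ is an eigenfunction of the elliptic operator $\mathcal C-2\Delta_{\rm sR}$, with eigenvalue $O(n^2)$. Its semiclassical measures for $h=1/n$ therefore have no escape of mass, and they are supported in $\{H_3^2\le1+7\eta\}$. Hence the component of $v$ on $(e_j)_{j>4\eta n}$ tends to $0$.

For $j\le4\eta n$, we use the classical formula
$$|\la e^{tX}e_0,e_j\ra|^2=\binom{2n+j-1}{j}(1-s)^{2n}s^j,\qquad s=\tanh^2(t/2).$$
Choose $s=j/(2n+j)$, so that $t=O(\sqrt\eta)$. By Stirling's formula, this coefficient is $\gtrsim n^{-1/2}$. Thus $e_j\otimes g$ is, up to a factor $O(n^{1/4})$, an average over the fiber rotations of $e^{tX}(e_0\otimes g)$. It is therefore $O(n^{-\infty})$ over the points of $M$ at distance greater than $t$ from $U$. If $\eta$ is small, these points include the projection of $\cO$.
\end{proof}

\appendix

\section{Semiclassical analysis at the scale $\hbar^{1/2}$}\label{a:pdo}

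We refer to~\cite[Ch.~4]{Zw} for the Weyl calculus. In a chart, the rescaling $z\mapsto\hbar^{1/2}z$ turns $\Op_\hbar^w$ into $\Op_1^w$. It turns $S_{1/2}$ into the space $\mathcal C_b^\infty(\IR^6)$ of functions with bounded derivatives.

\begin{proof}[Proof of Lemma~\ref{l:calculus}]
After rescaling, the derivatives of order $l$ of $a$ are $O(\hbar^{l/2})$. In the Moyal expansion of a commutator, the terms of even order cancel. The remainder after the Poisson bracket thus involves at least three derivatives of $a$, and it is $O(\hbar^{3/2})$. For the symmetrized product, the term of order one cancels and the remainder is $O(\hbar)$. The symbol $\hbar a_1$ contributes errors of the same sizes. This proves both formulas in a chart.

When we sum over the partition of unity $(\varrho_j)$, the first formula produces the additional term $\sum_j\Op^w_j(c\,\mathsf H_a\varrho_j)$, where $\Op^w_j$ is the quantization in the $j$-th chart. These symbols lie in $S_{1/2}$ and add up to zero. It is therefore enough to know that a change of coordinates modifies the quantization of such a symbol by $O(\hbar^{1/2})$.

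Locally, a change of coordinates is a linear map composed with the time one map of a time dependent vector field $Y_t$. Linear maps preserve the Weyl quantization. The flow of $Y_t$ acts on half-densities as the propagator of $\Op_\hbar^w(\xi\cdot Y_t)$. The claim follows by integrating in time the commutator formula already proved in a chart.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:blowup}]
Multiplying by an element of the partition of unity multiplies the blow-ups by nonnegative constants. We may thus work in one chart and, after rescaling, with a bounded sequence $(c_n)$ in $\mathcal C_b^\infty(\IR^6)$.

Let $T_z$ be the Weyl translations. Let $U$ be an operator with Schwartz Weyl symbol $g$ and Hilbert--Schmidt norm $1$, and set $U_z:=T_zUT_z^*$. Testing on the exponentials $c(z)=e^{i\zeta\cdot z}$, one finds
$$(2\pi)^{-3}\int U_z^*\Op_1^w(c)U_z\,dz=\Op_1^w\big(\mathsf m(D)c\big),\qquad\mathsf m(\zeta)=(2\pi)^{-3}\int\overline{g(z)}\,g(z+\mathsf J\zeta)\,dz,$$
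where $\mathsf J$ is a standard symplectic matrix. In particular, $\mathsf m(0)=1$ and $(2\pi)^{-3}\int U_z^*U_z\,dz=\operatorname{Id}$.

Fix $\eta>0$. Replacing $g$ by $b^{-3}g(\cdot/b)$ replaces $\mathsf m$ by $\mathsf m(\cdot/b)$. For $b$ large, the Calder\'on--Vaillancourt theorem gives $\|\Op_1^w(\mathsf m(D)c_n-c_n)\|\le\eta$ for all $n$. By approximating the kernel of $U$ in the Schwartz topology, we may also assume that $U$ has finite rank, at the cost of replacing $\eta$ by $2\eta$.

The range of $U$ is then a finite dimensional space of Schwartz functions. On its unit sphere, $\la\Op_1^w(c_n(z+\cdot))v,v\ra\le o(1)$ uniformly in $z$. Otherwise, by compactness, some blow-up would contradict the hypothesis. We conclude that
$$\la\Op_1^w(c_n)u,u\ra\le o(1)\,(2\pi)^{-3}\int\|U_zu\|^2dz+2\eta\|u\|^2=\big(o(1)+2\eta\big)\|u\|^2.\qedhere$$
\end{proof}

\begin{thebibliography}{CHT18}

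\bibitem[An08]{An} N.~Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008).

\bibitem[AN07]{AN} N.~Anantharaman and S.~Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007).

\bibitem[AR23]{AR} V.~Arnaiz and G.~Rivi\`ere, \emph{Quantum limits of perturbed sub-Riemannian contact Laplacians in dimension $3$}, arXiv preprint (2023).

\bibitem[BD18]{BD} J.~Bourgain and S.~Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).

\bibitem[Bo74]{Bo} L.~Boutet de Monvel, \emph{Hypoelliptic operators with double characteristics and related pseudo-differential operators}, Comm. Pure Appl. Math. 27 (1974).

\bibitem[BG81]{BG} L.~Boutet de Monvel and V.~Guillemin, \emph{The spectral theory of Toeplitz operators}, Ann. of Math. Studies 99, Princeton, 1981.

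\bibitem[BR75]{BR} R.~Bowen and D.~Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).

\bibitem[Br10]{Br} S.~Brooks, \emph{On the entropy of quantum limits for $2$-dimensional cat maps}, Comm. Math. Phys. 293 (2010).

\bibitem[CL25]{CL} L.~Charles and T.~Lefeuvre, \emph{Semiclassical defect measures of magnetic Laplacians on hyperbolic surfaces}, arXiv preprint (2025).

\bibitem[CdV79]{CdV} Y.~Colin de Verdi\`ere, \emph{Sur le spectre des op\'erateurs elliptiques \`a bicaract\'eristiques toutes p\'eriodiques}, Comment. Math. Helv. 54 (1979).

\bibitem[CHT18]{CHT} Y.~Colin de Verdi\`ere, L.~Hillairet and E.~Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians, I: quantum ergodicity and quantum limits in the $3$-dimensional contact case}, Duke Math. J. 167 (2018).

\bibitem[Dy19]{Dy} S.~Dyatlov, \emph{An introduction to fractal uncertainty principle}, J. Math. Phys. 60 (2019), arXiv:1903.02599.

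\bibitem[DJ18]{DJ} S.~Dyatlov and L.~Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018).

\bibitem[DJN22]{DJN} S.~Dyatlov, L.~Jin and S.~Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022).

\bibitem[FN04]{FN} F.~Faure and S.~Nonnenmacher, \emph{On the maximal scarring for quantum cat map eigenstates}, Comm. Math. Phys. 245 (2004).

\bibitem[FH19]{FH} T.~Fisher and B.~Hasselblatt, \emph{Hyperbolic flows}, EMS, 2019.

\bibitem[HPS77]{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[LS06]{LS} Y.~Last and B.~Simon, \emph{The essential spectrum of Schr\"odinger, Jacobi, and CMV operators}, J. Anal. Math. 98 (2006).

\bibitem[Me84]{Me} R.~Melrose, \emph{The wave equation for a hypoelliptic operator with symplectic characteristics of codimension two}, J. Anal. Math. 44 (1984/85).

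\bibitem[No26]{No} S.~Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.

\bibitem[Ri10]{Ri10} G.~Rivi\`ere, \emph{Entropy of semiclassical measures in dimension $2$}, Duke Math. J. 155 (2010).

\bibitem[Ri23]{Ri23} G.~Rivi\`ere, \emph{Asymptotic regularity of sub-Riemannian eigenfunctions in dimension $3$: the periodic case}, arXiv:2311.02990.

\bibitem[Zw12]{Zw} M.~Zworski, \emph{Semiclassical analysis}, Graduate Studies in Math. 138, AMS, 2012.

\end{thebibliography}

\end{document}
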